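\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}[1]{\lVert #1\rVert}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\dist}{dist}

\title{The Tur\'an density of tight cycles in large odd uniformity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\C^r_\ell$ be the $r$-uniform tight cycle on $\ell$ vertices. For large $\ell$ not divisible by $r$, its Tur\'an density was determined by Kam\v{c}ev, Letzter and Pokrovskiy when $r=3$, and by Sankar when $r=4$. We determine it for every sufficiently large odd $r$ and every sufficiently large $\ell$ coprime to $r$. It equals $(1-\mu^{r-1})/2$, where $\mu$ is the root in $(0,1)$ of $2^r\mu^{r-1}=(1+\mu^{r-1})(1-\mu)^{r-1}$. This number is irrational, and it is attained by an iterated parity construction. In particular, we obtain the Tur\'an density of all long tight cycles in every large prime uniformity.

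The main step is a stability theorem whose loss is subexponential in $r$. It is proved by a discharging argument on $(r-1)$-tuples of vertices.
\end{abstract}

\section{Introduction}

Given an $r$-uniform hypergraph (or \emph{$r$-graph}) $F$, let $\ex(n,F)$ be the largest number of edges in an $n$-vertex $r$-graph with no copy of $F$. The \emph{Tur\'an density} of $F$ is $\pi(F)=\lim_{n\to\infty}\ex(n,F)/\binom nr$. For graphs it is determined by the chromatic number, but for $r\ge3$ it is unknown even for many of the simplest hypergraphs; see Keevash's survey \cite{Kee}.

The \emph{tight cycle} $\C^r_\ell$ has vertex set $\mathbb Z_\ell$, and its edges are the sets of $r$ consecutive vertices. If $r\mid\ell$ then it is $r$-partite, so its Tur\'an density is zero \cite{Erd}. The remaining tight cycles play the role of odd cycles in graphs. Kam\v{c}ev, Letzter and Pokrovskiy \cite{KLP} proved that $\pi(\C^3_\ell)=2\sqrt3-3$ for all large $\ell$ with $3\nmid\ell$, matching an iterated construction of Mubayi and R\"odl \cite{MR}. They asked what happens for $r\ge4$, where they knew of no candidate for the optimal construction. Sankar \cite{San} then proved that $\pi(\C^4_\ell)=1/2$ for all large $\ell$ with $4\nmid\ell$. Here the optimal construction consists of the $4$-sets meeting a fixed half of the vertices in an odd number of points.

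We answer the question of \cite{KLP} for long cycles in infinitely many uniformities. The optimal construction is the natural combination of the two just mentioned.

\begin{example}[Iterated parity construction]\label{ex:main}
Let $r$ be odd and let $V_1\supseteq V_2\supseteq\dots\supseteq V_s=\emptyset$. For an $r$-set $e\subseteq V_1$, let $i(e)$ be the largest $i$ with $e\subseteq V_i$, and call the vertices of $e$ outside $V_{i(e)+1}$ its \emph{outer} vertices. Declare $e$ to be an edge if it has an even number of outer vertices.

Every edge has at least two outer vertices. Hence two edges $e,f$ with $r-1$ common vertices satisfy $i(e)=i(f)$. By parity, the vertex of $e\setminus f$ is outer if and only if the vertex of $f\setminus e$ is. Thus, along a tight cycle of length $\ell$, being outer is periodic with period $r$. If $\gcd(r,\ell)=1$, then all vertices of the cycle are outer, which is impossible as $r$ is odd. So the construction contains no $\C^r_\ell$ with $\gcd(r,\ell)=1$.
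\end{example}

For odd $r\ge3$, let $\mu=\mu_r$ be the unique solution in $(0,1)$ of
\begin{equation}\label{eq:mu}
2^r\mu^{r-1}=(1+\mu^{r-1})(1-\mu)^{r-1},\qquad\text{and put}\qquad \delta_r=\frac{1-\mu^{r-1}}2 .
\end{equation}
With $|V_{i+1}|\approx\frac{1-\mu}2|V_i|$, Example~\ref{ex:main} has density tending to $\delta_r$ (see Section~\ref{sec:optimal}). For $r=3$ it is the Mubayi--R\"odl construction, and $\delta_3=2\sqrt3-3$. We have $\delta_5\approx0.4961$, and in general $\delta_r$ is irrational and satisfies
\[
\delta_r=\frac12-\big(2^{-5/3}+o(1)\big)\,3^{1-r}.
\]
Our main result is the matching upper bound.

\begin{theorem}\label{thm:main}
Let $r$ be a sufficiently large odd integer, and let $\ell$ be sufficiently large in terms of $r$. If $\gcd(r,\ell)=1$ then $\pi(\C^r_\ell)=\delta_r$. Otherwise, $\pi(\C^r_\ell)<\delta_r$.
\end{theorem}

In particular, if $r$ is a large prime, then every long $r$-uniform tight cycle has Tur\'an density $0$ or $\delta_r$, according to whether or not $r$ divides its length. We know of no earlier determination of a non-zero Tur\'an density of a tight cycle in an odd uniformity other than $3$. The proof does require $r$ to be very large, and it leaves the case $r=5$ open.

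\subsection*{Related results}

Using flag algebras, Bodn\'ar, Le\'on, Liu and Pikhurko \cite{BLLP} extended the theorem of \cite{KLP} to all $\ell\ge7$ with $3\nmid\ell$. Chen, Hou, Liu, Zhang and Zhao \cite{CHLZZ} proved that $\pi(\C^4_\ell)=1/2$ for all $\ell\ge10$ with $\ell\equiv2\pmod4$. Parity constructions had appeared earlier in the Tur\'an problem for expanded triangles \cite{Fra,KS}.

In arbitrary uniformity, Sankar \cite{San} characterised the hypergraphs that avoid homomorphic images of all tight cycles in a given residue class. She did so by attaching a permutation group to each edge, and we use the transpositions in this group. Two variants of the Tur\'an density have also been studied for tight cycles in arbitrary uniformity: the codegree density by Ma and Rong \cite{MaR}, and the $(r-2)$-uniform density by Lamaison, Sun and Zhou \cite{LSZ}.

\section{Proof overview}\label{sec:overview}

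Throughout, $k=r-1$ and $V$ is a vertex set of size $n$. The \emph{measure} of $X\subseteq V^s$ is $\m X=|X|/n^s$. Expectations are uniform unless stated otherwise, and $\int_Xf(x)\,dx$ means $\frac1n\sum_{x\in X}f(x)$. We identify an $r$-graph $H$ with the set of all orderings of its edges. So edges are ordered tuples from now on, and $\m H$ is the density of $H$.

For a tuple $z$, we write $z_p$ for its entry in position $p$, $z-p$ for the tuple with that entry deleted, and $z^{p\to y}$ for the tuple with that entry replaced by $y$. A \emph{face} is any element $S$ of $V^k$. Its neighbourhood is $N(S)=\{v:(S,v)\in H\}$ and its degree is $d(S)=\m{N(S)}$. The \emph{link} of a vertex $v$ is the set of faces $S$ with $v\in N(S)$. We write $x_+=\max(x,0)$.

As in \cite{KLP}, a \emph{pseudocycle} of length $\ell$ is a cyclic sequence of $\ell$ vertices, possibly with repetitions, in which any $r$ consecutive terms form an edge. We use the following standard consequence of supersaturation and blowing up.

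\begin{theorem}[see {\cite[Section 2]{Kee}}]\label{thm:blowup}
Every $r$-graph $G$ with no pseudocycle of length $\ell$ has $\m G\le\pi(\C^r_\ell)$. The maximum of $\m G$ over such $r$-graphs on $n$ vertices tends to $\pi(\C^r_\ell)$ as $n\to\infty$.
\end{theorem}

A \emph{walk} is a sequence of edges in which consecutive edges differ in at most one position. Two edges are \emph{connected} if some walk joins them, and their \emph{distance} is the least number of steps in such a walk. The \emph{$\ell$-shift} of $(x_1,\dots,x_r)$ is $(x_{1+\ell},\dots,x_{r+\ell})$, with indices modulo $r$. Let $\F_\ell$ be the class of $r$-graphs in which no edge is connected to its own $\ell$-shift, and let
\[
\lambda_\ell=\sup\{\m H:H\in\F_\ell\}.
\]
In Section~\ref{sec:walks} we recall that, for large $\ell$, an $r$-graph with no pseudocycle of length $\ell$ becomes a member of $\F_\ell$ after deleting few edges.

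A \emph{parity set} is the set of all $z\in V^r$ whose number of entries in $B$ has a prescribed parity, for some $B\subseteq V$. The following stability theorem is the heart of the paper. In it $r$ may be even or odd.

\begin{theorem}\label{thm:stability}
Let $r$ be sufficiently large and let $\ell$ be arbitrary. Then $\lambda_\ell\le1/2$. Moreover, if $0<\rho\le1/2$ and $H\in\F_\ell$ has $n\ge1/\rho$ vertices and $\m H\ge\lambda_\ell-\rho^2$, then there is a parity set $P$ with
\[
\m{H\triangle P}\le\exp(r^{3/4})\,(1-2\lambda_\ell)+O_r(\rho).
\]
\end{theorem}

To explain the proof, call a face \emph{heavy} if its degree exceeds $1/2$, and \emph{light} otherwise. In a parity set, heavy and light faces have complementary degrees, and their numbers differ by an exponentially small amount. This remains true for a wide range of sizes of $B$, so a useful inequality has to be almost exact on a whole family of examples. We weight the faces so that those with degree near $0$ or $1$ count much more than the others. Near-extremality implies that the light faces barely outweigh the heavy ones. We then show how the light faces can pay for all the heavy ones, with something left over wherever $H$ does not look locally like a parity set. The payments are designed to be exact in a parity set, and the steepness of the weights absorbs the errors caused by irregularities.

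In our application $1-2\lambda_\ell$ is at most about $3^{-r}$, so an extremal hypergraph is within $3^{-r+o(r)}$ of a parity set. A family of tuples this small has projections about three times as dense as itself. In Section~\ref{sec:exact} we use this expansion to show that edges of the wrong parity cannot outnumber the missing edges they force. This gives the recursive inequality behind Theorem~\ref{thm:main}.

\section{Walks and links}\label{sec:walks}

The first lemma is a version of the reductions in \cite{KLP,San}. We include the short proof.

\begin{lemma}\label{lem:walks}
Let $G$ be an $r$-graph and let $\ell>r$.
\begin{enumerate}[label=\rm(\alph*)]
\item If $G$ has a pseudocycle of length $\ell$, then $G\notin\F_\ell$.
\item If some edge is at distance at most $\ell/r$ from its $\ell$-shift, then $G$ has a pseudocycle of length $\ell$.
\item Let $\eps>0$ and $\ell\ge r(2r+1)\eps^{-r}$. If $G$ has no pseudocycle of length $\ell$, then it has a subgraph $H\in\F_\ell$ with $\m H\ge\m G-r\eps$.
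\end{enumerate}
\end{lemma}

\begin{proof}
(a) Extend the pseudocycle periodically to $v_1,v_2,\dots$, and order each window of $r$ consecutive terms by putting $v_i$ in position $i$ modulo $r$. These windows form a walk, which after $\ell$ steps reaches an edge whose $\ell$-shift is the initial edge.

(b) Let $e_0,\dots,e_s$ be a walk with $sr\le\ell$ in which $e_0$ is the $\ell$-shift of $e_s$. Concatenate these tuples and keep repeating $e_s$, stopping when there are $\ell+r$ terms. Every window is a reordering of some $e_i$, and the last window is $e_0$. So the first $\ell$ terms form a pseudocycle.

(c) As long as some face has degree in $(0,\eps)$, delete all edges containing its vertices. The density drops by at most $r\eps$ in total. In the resulting $r$-graph $H$, changing the entries one at a time shows that each edge is within distance $r$ of at least $(\eps n)^r$ edges. Considering every $(2r+1)$-th edge of a shortest walk, we see that connected edges have distance at most $(2r+1)\eps^{-r}$. Now (b) gives $H\in\F_\ell$.
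\end{proof}

Let $H\in\F_\ell$. For an edge $e$, the permutations of positions that take $e$ to an edge connected to $e$ form a group, and connected edges have the same group. Call positions $p,q$ \emph{exchangeable} in $e$ if $p=q$ or this group contains the transposition $(p\,q)$. This is an equivalence relation. It has at least two classes, since the group does not contain the $\ell$-shift.

For $T\in V^{r-2}$, let $H_T$ be the graph on $V$ in which $xy$ is an edge if $(T,x,y)\in H$. Whether the last two positions are exchangeable in $(T,x,y)$ depends only on the component of $H_T$ containing $xy$. We call the component \emph{split} if they are not exchangeable. All other components, including isolated vertices, are \emph{plain}. A split component is bipartite, since following a closed walk of odd length in $H_T$ would connect $(T,x,y)$ to $(T,y,x)$.

For a face $S$ and $p\in[k]$, we identify each vertex $y$ of $H_{S-p}$ with the face $S^{p\to y}$, which has the same neighbourhood. The \emph{$p$-component} of $S$ is the component of $H_{S-p}$ containing $S_p$. The position $p$ is called split or plain for $S$ according to the type of this component. So if $v\in N(S)$, then $p$ is plain for $S$ exactly when $p$ and $r$ are exchangeable in $(S,v)$.

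\begin{lemma}\label{lem:links}
Let $S$ be a face of positive degree with $j$ split positions. Then $j\ge1$. Let $y$ lie in the $p$-component of $S$.
\begin{enumerate}[label=\rm(\alph*)]
\item If $p$ is plain, or if $p$ is split and $y$ is on the same side as $S_p$, then $S^{p\to y}$ has the same split positions as $S$.
\item If $p$ is split and $y$ is on the other side, then the number of plain positions of $S^{p\to y}$ is at most $j-1$ and does not depend on $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $v\in N(S)$. Since $(S,v)$ has at least two classes of positions, $j\ge1$. A path from $S_p$ to $y$ in $H_{S-p}$ connects $(S,v)$ to an edge $e$ that agrees with it outside positions $p$ and $r$. The vertex $y$ is in position $p$ of $e$ if the path has even length, and in position $r$ otherwise. If $p$ is plain, we may exchange these two positions. This proves (a). In (b), $y$ is in position $r$ of $e$. So the plain positions of $S^{p\to y}$ are the positions other than $p$ that are exchangeable with $p$ in $(S,v)$, and all of these are split for $S$.
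\end{proof}

\section{The density of the iterated construction}\label{sec:optimal}

Let $r$ be odd. Equation \eqref{eq:mu} says that $(1+\mu^{-k})(1-\mu)^k=2^r$. The left-hand side decreases from $\infty$ to $0$ on $(0,1)$, so $\mu$ is well defined. It is an algebraic integer. Hence $\mu^k\in(0,1)$ is irrational, and so is $\delta_r$. Rewriting the equation as $1/\mu=1+2\big(2/(1+\mu^k)\big)^{1/k}$ gives $\mu<1/3$ and $\mu^k=(2^{-2/3}+o(1))3^{-k}$.

If $V=A\cup B$ is a partition with $\m A=a$, then the tuples with a positive even number of entries in $B$ have measure
\[
f(a)=\frac{1-(1-2a)^r}2-a^r .
\]

\begin{proposition}\label{prop:opt}
For $0\le a\le1$ we have $f(a)\le\delta_r(1-a^r)$, with equality at $a_0=(1-\mu)/2$.
\end{proposition}

\begin{proof}
Put $\phi(a)=f(a)+\delta_ra^r$, so that $\phi'(a)/r=(1-2a)^k-(1-\delta_r)a^k$. By \eqref{eq:mu}, $(1-\delta_r)a_0^k=\mu^k$, so $\phi'(a_0)=0$. Since $k$ is even, and $|1-2a|/a$ decreases on $(0,1/2]$ and increases on $[1/2,1]$, the maximum of $\phi$ is attained at $a_0$ or at $1$. Finally, $\phi(1)=\delta_r$ and $\phi(a_0)=(1-\mu^r)/2-\mu^k(1-\mu)/2=\delta_r$.
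\end{proof}

Taking $|V_{i+1}|=\lfloor a_0|V_i|\rfloor$ in Example~\ref{ex:main} gives limiting density $f(a_0)\sum_{i\ge0}a_0^{ri}=\delta_r$. Therefore
\begin{equation}\label{eq:lower}
\pi(\C^r_\ell)\ge\delta_r\qquad\text{whenever }\gcd(r,\ell)=1 .
\end{equation}

\section{Stability with discharging}\label{sec:stability}

In this section we prove Theorem~\ref{thm:stability}. Let $r$ be large and let $H\in\F_\ell$. For a face $S$, put $a(S)=\min(d(S),1-d(S))$. Let $\sigma(S)=1$ if $S$ is light and $\sigma(S)=-1$ if $S$ is heavy. Define
\[
\eta=r^{-3},\qquad K=r^{2/3},\qquad w(\alpha)=(1-2\alpha)_+\,(\alpha+\eta)^{-K},\qquad Z=\E_S\big[\sigma(S)\,w(a(S))\big].
\]
For $X,Y\subseteq V$, let $\dist(X,Y)=\min(\m{X\triangle Y},1-\m{X\triangle Y})$. This is the distance between the unordered bipartitions defined by $X$ and $Y$, and it satisfies the triangle inequality. The theorem will follow from two bounds on $Z$.

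\begin{lemma}\label{lem:upper}
Under the hypotheses of Theorem~\ref{thm:stability}, $Z\le\eta^{-K}(1-2\lambda_\ell)+O_r(\rho)$.
\end{lemma}

\begin{lemma}\label{lem:lower}
For every $H\in\F_\ell$ we have $\E_{T,x,x'}\dist\big(N(T,x),N(T,x')\big)\le r^6Z$, where $T\in V^{r-2}$ and $x,x'\in V$.
\end{lemma}

\subsection{Adding new vertices}

The next proof alters the link of a vertex by an exchange similar to that in Hajnal's lemma on maximum independent sets \cite{Haj}.

\begin{proof}[Proof of Lemma~\ref{lem:upper}]
For $v\in V$ and $0<s\le1/2$, consider the family of faces
\[
\mathcal I=\{S:d(S)>1-s\}\cup\{S:v\in N(S),\ d(S)\ge s\}.
\]
Any two members of $\mathcal I$ have a common neighbour: either $v$ is one, or their degrees add up to more than $1$. Form $H^+$ by adding $\lceil\rho n\rceil$ new vertices, each with link $\mathcal I$.

We claim that $H^+\in\F_\ell$. Map the edges of $H^+$ to edges of $H$ by replacing the new vertex, if there is one, by a neighbour in $H$ of the remaining face. Choose this neighbour independently of the order of the face, so that the map commutes with reordering. Suppose that two edges $e,e'$ of $H^+$ differ only in position $p$. If they have a new vertex in a position $q\ne p$, then a common neighbour of $e-q$ and $e'-q$ shows that their images are connected in $H$. Otherwise their images agree outside $p$. So connected edges have connected images, which proves the claim.

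Write $\rho'=\lceil\rho n\rceil/n\in[\rho,2\rho]$. Then $\m H+r\rho'\m{\mathcal I}\le\lambda_\ell(1+\rho')^r$. Since $\m H\ge\lambda_\ell-\rho^2$, this gives $\m{\mathcal I}\le\m H+O_r(\rho)$. Averaging over $v$, we obtain, uniformly in $s$,
\begin{equation}\label{eq:threshold}
\E_S\big[\sigma(S)\,a(S)\,\one_{a(S)<s}\big]\ge-O_r(\rho).
\end{equation}
By convexity of $s\mapsto(s+\eta)^{-K}$, the function
\[
W(s)=(1-2s)\,\frac{\eta^{-K}-(s+\eta)^{-K}}s
\]
is non-increasing on $(0,1/2]$. It is bounded by $K\eta^{-K-1}$ and vanishes at $1/2$. Integrating \eqref{eq:threshold} against $-W'(s)$ therefore gives
\[
\eta^{-K}\,\E_S\big[\sigma(S)(1-2a(S))\big]-Z=\E_S\big[\sigma(S)\,a(S)\,W(a(S))\big]\ge-O_r(\rho).
\]
The first expectation equals $\E_S[1-2d(S)]=1-2\m H$, and the lemma follows.
\end{proof}

\subsection{The discharging rules}

For $0\le i\le k-1$ and $0<t\le1$, let
\[
I_i(t)=\int_0^1(1-\xi)^i(1-t\xi)^{k-1-i}\,d\xi .
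\]
Terms of the form $0\cdot I_{-1}$ and $0\cdot I_k$ are read as zero.

\begin{proposition}\label{prop:I}
The quantity $I_i=I_i(t)$ lies in $[1/k,1]$ and is non-increasing in both $i$ and $t$. Moreover:
\begin{enumerate}[label=\rm(\alph*)]
\item $iI_{i-1}+(k-i)tI_i=1$ for $1\le i\le k$, and $ktI_0\le1$;
\item $iI_{i-1}-hI_{h-1}\ge(i-h)t/k$ for $0\le h\le i\le k$;
\item $I_i\ge\big(1-\frac{i-j}{(k-1)t}\big)I_j$ for $0\le j\le i\le k-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first sentence follows from $1-\xi\le1-t\xi\le1$. For (a), integrate the derivative of $(1-\xi)^i(1-t\xi)^{k-i}$. Part (b) is clear if $h=0$ or $h=i$. Otherwise, by (a), its left-hand side equals $t\big((k-h)I_h-(k-i)I_i\big)\ge t(i-h)I_h$. For (c), let $u$ be the integrand of $I_j$. Then $-u'\ge(k-1)tu$, so integration by parts gives $(k-1)t\int_0^1\xi u\le I_j$. Now use $I_i\ge\int_0^1(1-\xi)^{i-j}u\ge I_j-(i-j)\int_0^1\xi u$.
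\end{proof}

For $0\le\alpha\le1/2$, define
\[
t(\alpha)=\frac{\max(\alpha,\eta)}{1-\max(\alpha,\eta)},\qquad
F_i(\alpha)=w(\alpha)\,t(\alpha)\,I_i(t(\alpha)),\qquad g(\alpha)=\frac{w(\alpha)}{1-\alpha}.
\]
The logarithmic derivatives of $t(\alpha)$ and $1/(1-\alpha)$ are at most $4/(\alpha+\eta)$. So each $F\in\{w,g,F_0,\dots,F_{k-1}\}$ is the product of $(1-2\alpha)(\alpha+\eta)^{-K/2}$ and a positive non-increasing function. In particular $F$ is non-increasing, and
\begin{equation}\label{eq:steep}
F(\alpha)\ge F(\beta)\exp\Big(\frac{K(\beta-\alpha)}{6a}\Big)\qquad\text{if }\alpha\le\beta\le a\le\tfrac12\text{ and }a\ge\tfrac\eta2 .
\end{equation}
As $t\ge\eta$ and $(\alpha+\eta)^{-K}\ge1$, we also have, for $\alpha\le\beta\le1/2$,
\begin{equation}\label{eq:linear}
F_i(\alpha)\ge\frac\eta kw(\alpha),\qquad F_i(\alpha)-F_i(\beta)\ge\frac{2\eta}k(\beta-\alpha),\qquad g(\alpha)-g(\beta)\ge2(\beta-\alpha).
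\end{equation}

Give each light face $S$ a charge $w(\alpha)$, where $\alpha=d(S)$. Suppose that $S$ has $i$ plain positions. For each split position $p$, it hands $F_i(\alpha)$ to its $p$-component. (Components arising from different positions $p$ are treated as different objects.) It also sets aside a \emph{reserve} of $iI_{i-1}(t(\alpha))w(\alpha)$. By Proposition~\ref{prop:I}(a), it can afford all of this.

Call a split component \emph{active} if it has a heavy vertex, and \emph{idle} otherwise. Charge now moves according to three rules.

\medskip\noindent\textbf{Rule 1 (active components).}
An active component has sides $C,D$ with $\m D>1/2$. Put $a_*=1-\m D$. The vertices of $D$ have degree at most $\m C\le a_*$, so all the heavy vertices lie in $C$. By Lemma~\ref{lem:links}(b), the vertices of $D$ all have the same number $i$ of plain positions. Put
\[
\Phi=\int_D\frac{F_i(d(y))+F_i(a_*)}2\,dy,\qquad
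\psi(x)=\begin{cases}\min\big(w(a_*),\,r^5w(a(x))\big)&\text{if $x\in C$ is heavy,}\\0&\text{otherwise.}\end{cases}
\]
The component pays $\Phi\,\psi(x)/\int\psi$ to each heavy $x\in C$. In total it pays $n\Phi$, which is at most what it was handed.

\medskip\noindent\textbf{Rule 2 (idle components).}
Consider an idle component of measure $s$. The vertices on its larger side have degree at most $s/2$, so by \eqref{eq:linear} it was handed at least $\frac\eta{2k}w(s/2)$ per vertex on average. For each of its faces $S$, each $q\in[k]$ and each $v\in V$, it pays $r^{-6}w(s/2)/n$ to $S^{q\to v}$. This uses at most half of what it was handed.

\medskip\noindent\textbf{Rule 3 (reserves).}
Let $S$ be light, with degree $\alpha$ and with $i$ plain positions, and let $v\notin N(S)$. Call a plain position $p$ \emph{eligible} if $S^{p\to v}$ is heavy and $a(S^{p\to v})\ge\alpha$. If there are $h$ eligible positions, then for each eligible $p$ the face $S$ pays
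\[
\frac1n\cdot\frac{g(\alpha)+g(a(S^{p\to v}))}2\cdot I_{h-1}(t(\alpha))
\]
to $S^{p\to v}$. The reserve amounts to $iI_{i-1}(t(\alpha))g(\alpha)/n$ for each $v\notin N(S)$, so it covers these payments by Proposition~\ref{prop:I}(b).

\subsection{Paying for the heavy faces}

\begin{lemma}\label{lem:paid}
Every heavy face $S$ receives at least $w(a(S))$.
\end{lemma}

\begin{proof}
Write $a=a(S)$, $t=t(a)$ and $I_i=I_i(t)$. Note that $a>0$, as the entries of $S$ are not in $N(S)$. Let $j\ge1$ be the number of split positions of $S$, and put
\[
\phi_1=jI_{j-1},\qquad\phi_2=(k-j)tI_j,\qquad\zeta=\frac{(1-a)t}a\ge1 .
\]
Then $\phi_1+\phi_2=1$. If $a\ge\eta$ then $\zeta=1$, and if $a<\eta$ then $\phi_2\le kt\le1/2$. In both cases
\begin{equation}\label{eq:balance}
\zeta\phi_1+\phi_2/\zeta\ge1 .
\end{equation}

In this proof $p$ denotes a split position of $S$, and $q$ a plain one. The $p$-component is active. We write $C_p,D_p,a_p,\Phi_p,\psi_p$ for its data in Rule 1, where $a_p=1-\m{D_p}$. Here $S_p\in C_p$ and $N(S)\subseteq D_p$, so $a_p\le a$. Let $U_q$ be the vertex set of the $q$-component, and put $a_q=1-\m{U_q}$. Since $N(S)\subseteq U_q$, we have $a_q\le a$, and $U_q$ contains every heavy vertex of $H_{S-q}$.

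\begin{claim}\label{cl:cross}
If $y\in C_p\cap U_q$ and $S^{p\to y}$ is heavy, then the $p$-component of $S^{q\to y}$ is idle and has measure at most $a(S^{p\to y})$. In particular, $S^{q\to y}$ is light.
\end{claim}

\begin{proof}
Let $T$ consist of $y$ and the entries of $S$ outside positions $p,q$. By Lemma~\ref{lem:links}(a), $p$ is split for $S^{q\to y}$ and $q$ is plain for $S^{p\to y}$. So in $H_T$ the vertex $S_p$ is in a split component, while $S_q$ is in a plain component of measure at least $d(S^{p\to y})$. The former component therefore has measure at most $a(S^{p\to y})<1/2$.
\end{proof}

\noindent\emph{Payments along split positions.}
By \eqref{eq:linear}, $\Phi_p\ge r^{-4}w(a_p)/2$. Also $\int\psi_p\le a\,w(a_p)$. If $\psi_p(S_p)=r^5w(a)$ for some $p$, then Rule 1 already gives $S$ at least $rw(a)/2$. So we may assume that $\psi_p(S_p)=w(a_p)$ for every $p$. Then, using Lemma~\ref{lem:links}(b), the $p$-component pays $S$ at least
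\begin{equation}\label{eq:down}
\Phi_p/a\ge(1-a)F_{j-1}(a)/a=\zeta I_{j-1}w(a).
\end{equation}
If $a\le\eta/2$, then $\zeta\ge2$ and $\phi_1\ge1/2$, and we are done. We are also done if $j=k$, as then $\phi_1=1$. So assume that $a>\eta/2$ and $j\le k-1$.

\medskip\noindent\emph{Payments along plain positions.}
For $y\notin N(S)$, let $\Delta(y)$ be the number of plain positions $q$ for which $S^{q\to y}$ is heavy, and put
\[
\nu(y)=\min\Big(1,\frac{\Delta(y)}{(k-1)t}\Big),\qquad\Lambda=\frac1a\int_{V\setminus N(S)}\nu(y)\,dy .
\]
Fix $q$ and $y\notin U_q$. The face $S'=S^{q\to y}$ has degree at most $a_q$, and $S_q\notin N(S')$. If $q$ is split for $S'$, then the $q$-component of $S'$ has measure at most $a_q$ and is idle. By Rule 2, $S$ receives on account of $S'$ at least
\begin{equation}\label{eq:upidle}
r^{-6}w(a_q/2)/n .
\end{equation}
If $q$ is plain for $S'$, apply Rule 3 to $S'$ and $v=S_q$. The position $q$ is eligible. For a position $s\ne q$, the face $(S')^{s\to v}$ is a reordering of $S^{s\to y}$, so $h\le1+j+\Delta(y)$. By Proposition~\ref{prop:I}, $S$ receives from $S'$ at least
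\begin{equation}\label{eq:upplain}
\frac1n\cdot\frac{g(a_q)+g(a)}2\cdot\max\Big(\frac1k,\ (1-\nu(y))I_j\Big).
\end{equation}
Both \eqref{eq:upidle} and \eqref{eq:upplain} are at least $r^{-6}w(a_q)/n$. Write $a_q=(1-\eps_q)a$. We distinguish three cases.

\medskip\noindent\emph{Case 1: $a_q<r^{-5}$ for some $q$.}
Fix any $p$, and let $Y$ be the set of $y\in C_p$ such that $S^{p\to y}$ is heavy and $a(S^{p\to y})\le3a/2$. If $\m Y\le2r^{-5}$, then by \eqref{eq:steep}
\[
\int\psi_p\le2r^{-5}w(a_p)+r^5w(3a/2)\le3r^{-5}w(a_p).
\]
So the $p$-component pays $S$ at least $r^5\Phi_p/3\ge w(a)$. Otherwise $\m{Y\cap U_q}\ge r^{-5}$. By Claim~\ref{cl:cross} and Rule 2, applied to the faces $S^{q\to y}$ with $y\in Y\cap U_q$, the face $S$ receives at least $r^{-11}w(3a/4)\ge r^{-11}e^{K/24}w(a)\ge w(a)$.

\medskip\noindent\emph{Case 2: $a_q\ge r^{-5}$ and $\eps_q\ge r^{-3/5}$ for some $q$.}
Summing over $y\notin U_q$, the face $S$ receives at least $r^{-11}w(a_q)\ge r^{-11}\exp(r^{1/15}/6)\,w(a)\ge w(a)$.

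\medskip\noindent\emph{Case 3: $\eps_q<r^{-3/5}$ for every $q$.}
By \eqref{eq:steep}, we have $r^{-6}w(a_q/2)\ge2w(a_q)\ge g(a_q)\ge(1+K\eps_q/6)g(a)$. So both \eqref{eq:upidle} and \eqref{eq:upplain} are at least $(1+K\eps_q/12)g(a)(1-\nu(y))I_j/n$. Moreover,
\[
\int_{V\setminus U_q}(1-\nu(y))\,dy\ge(a_q-a\Lambda)_+\ge a(1-\eps_q)(1-2\Lambda)_+ .
\]
As $ag(a)=w(a)t/\zeta$, the amount that $S$ receives along $q$ is at least
\begin{equation}\label{eq:up}
(1+K\eps_q/16)\,(1-2\Lambda)_+\cdot\frac{tI_j}\zeta\,w(a).
\end{equation}
In view of \eqref{eq:balance} and \eqref{eq:down}, it remains to make up for the factor $1-2\Lambda$. We do so in one of two ways, depending on $t$.

Suppose first that $t>r^{-1/2}$. If $y\notin N(S)$ and $S^{q\to y}$ is heavy, then $y$ lies in $U_q\setminus N(S)$, a set of measure $\eps_qa$. Hence
\[
\Lambda\le\frac1{(k-1)t}\sum_q\eps_q\le r^{-1/10}.
\]
There are $k-j\le k-1$ plain positions, so
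\[
\sum_q(1+K\eps_q/16)(1-2\Lambda)\ge k-j+\Big(\frac K{32}-\frac2t\Big)\sum_q\eps_q\ge k-j .
\]
Thus $S$ receives at least $(\zeta\phi_1+\phi_2/\zeta)w(a)\ge w(a)$.

Suppose now that $t\le r^{-1/2}$. Here we improve \eqref{eq:down}. Fix $p$, and let $c$ be the measure of the heavy vertices in $C_p$. These vertices lie outside $N(S)$, and they have $\Delta(y)=0$ by Claim~\ref{cl:cross}. Hence $a\Lambda\le a-c$. Counting the edges between $C_p$ and $D_p$ gives $\int_{D_p}d(y)\,dy\le c\m{D_p}+(a-c)/2$. Since $\m{D_p}\ge1-a\ge3/4$, we get
\[
\int_{D_p}(a-d(y))\,dy\ge(a-c)\big(\m{D_p}-\tfrac12\big)\ge\frac{a\Lambda}3\m{D_p}.
\]
By \eqref{eq:steep}, $F_{j-1}(d(y))\ge F_{j-1}(a)\big(1+K(a-d(y))/(6a)\big)$ for $y\in D_p$. Therefore $\Phi_p\ge\m{D_p}F_{j-1}(a)(1+K\Lambda/36)$, which improves \eqref{eq:down} by a factor of $1+K\Lambda/36$. Together with \eqref{eq:up}, this shows that $S$ receives at least
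\[
\Big(\zeta\phi_1\big(1+K\Lambda/36\big)+(1-2\Lambda)\phi_2/\zeta\Big)w(a).
\]
This is at least $w(a)$ by \eqref{eq:balance}, because $\phi_2\le kt\phi_1\le r^{1/2}\phi_1$ and $K/36\ge2r^{1/2}$.
\end{proof}

\subsection{The unspent charge}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
By Lemma~\ref{lem:paid}, the total charge not spent in Rules 1--3 is at most $Zn^k$. We work in the graphs $H_T$, writing $N(x)$ and $d(x)$ for $N(T,x)$ and $d(T,x)$. Put
\[
\gamma(x,x')=\begin{cases}1-2d(x)&\text{if $x$ and $x'$ are light,}\\(1-d(x)-d(x'))_+&\text{if $x$ is light and $x'$ is heavy,}\\0&\text{if $x$ is heavy.}\end{cases}
\]
Each $H_T$ has at most one active component. If it has one, let $X_T=\int_D(a_*-d(y))\,dy$, which is the measure of the non-adjacent pairs in $D\times(V\setminus D)$. Otherwise let $X_T=0$. Calling a vertex or an edge of $H_T$ idle, split or plain when its component is, define
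\[
R_1=\E_TX_T,\qquad R_2=\E_T\int_{x\text{ idle}}(1-2d(x)),\qquad R_3=\E_T\iint_{x\text{ plain},\ x'\notin N(x)}\gamma(x,x').
\]
By \eqref{eq:linear}, Rule 1 leaves at least $\frac\eta kR_1n^k$ unspent, and Rule 2 leaves at least $\frac\eta{2k}R_2n^k$. In Rule 3, fix $S$ and $v$. Each ineligible plain position leaves at least $\frac\eta{kn}(1-2\alpha)$, by Proposition~\ref{prop:I}(b). Each eligible position $p$ leaves at least $\frac1{kn}(a(S^{p\to v})-\alpha)$, by \eqref{eq:linear}. So Rule 3 leaves at least $\frac\eta kR_3n^k$. Altogether,
\[
R:=R_1+R_2+R_3\le2r^4Z .
\]

We first consider adjacent pairs. In an active component, for $x\in C$ and $y\in D$, we have $1-d(x)-d(y)=(\m D-d(x))+(a_*-d(y))$, and each bracket integrates to at most $X_T$. In an idle component, $1-d(x)-d(y)$ is the average of $1-2d(x)$ and $1-2d(y)$. Hence, integrating over ordered pairs,
\[
\E_T\iint_{xy\text{ a split edge}}(1-d(x)-d(y))\le4R .
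\]
In other words, for any two positions $p,s$, the expectation over $e\in V^r$ of $\m{V\setminus(N(e-p)\cup N(e-s))}$, counted only when $e$ is an edge in which $p,s$ are not exchangeable, is at most $4R$.

If $p,q$ are exchangeable in an edge $e$, then some position $s$ is exchangeable with neither. Both $N(e-p)$ and $N(e-q)$ are disjoint from $N(e-s)$. So their symmetric difference is covered by $V\setminus(N(e-p)\cup N(e-s))$ and $V\setminus(N(e-q)\cup N(e-s))$. Summing over the choices of $s$ gives
\[
R':=\E_T\iint_{xy\text{ a plain edge}}\m{N(x)\triangle N(y)}\le8rR .
\]

Now we bound the average of $\dist(N(x),N(x'))$. Suppose that $H_T$ has an active component. The vertices outside it have measure at most $2X_T$, so $\int\dist(N(x),D)\,dx\le4X_T$. Such $T$ therefore contribute at most $8R_1$. For all other $T$, we divide the pairs $(x,x')$ into three kinds.
\begin{itemize}
\item \emph{Pairs on the same side of an idle component.} Both neighbourhoods lie in the opposite side. So these pairs contribute at most four times the measure of the non-adjacent pairs in the product of the two sides. The smaller side has measure at most $1/2$, so this measure is at most the integral of $1/2-d(y)$ over the larger side. The contribution is at most $2R_2$.
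\item \emph{Plain edges.} These contribute at most $R'$.
\item \emph{All other pairs.} Here we use
\[
\dist(N(x),N(x'))\le1-\m{N(x)\triangle N(x')}\le\gamma(x,x')+\gamma(x',x)+2\m{N(x)\cap N(x')}.
\]
The vertex $x$ is either idle, or plain and non-adjacent to $x'$. So each $\gamma$ term contributes at most $R_2+R_3$. If $y$ is a common neighbour of such a pair, then $xy$ is a plain edge and $x'\in N(y)\setminus N(x)$. So the last term contributes at most $2R'$.
\end{itemize}
The total is at most $8R+3R'\le r^6Z$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stability}}

Blowing up preserves both density and membership of $\F_\ell$, so for every $\rho$ there is an $H$ as in the theorem. By Lemma~\ref{lem:lower}, $Z\ge0$. Letting $\rho\to0$ in Lemma~\ref{lem:upper} gives $\lambda_\ell\le1/2$.

Now fix $H$. Changing one entry at a time and using Lemma~\ref{lem:lower}, we find that $\E\dist(N(S),N(S'))\le r^7Z$ for independent random faces $S,S'$. So there is a set $B$ with $\E_S\dist(N(S),B)\le r^7Z$. Define $\chi(z)=\one_H(z)+\sum_p\one_B(z_p)$ modulo $2$. Outside a set of measure $r^7Z$, the function $\chi$ agrees with a function of the first $k$ entries. Resampling the last entry thus changes $\chi$ with probability at most $2r^7Z$, and by symmetry the same holds for every entry. Hence $\chi$ differs at two independent random tuples with probability at most $2r^8Z$, so it is constant outside a set of measure $2r^8Z$. That is, $\m{H\triangle P}\le2r^8Z$ for some parity set $P$. The theorem follows from Lemma~\ref{lem:upper}, since $2r^8\eta^{-K}\le\exp(r^{3/4})$ for large $r$.\qed

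\section{Hypergraphs with no pseudocycle of a given length}\label{sec:exact}

In this section we prove Theorem~\ref{thm:main}. By \eqref{eq:lower}, it suffices to establish the following.

\begin{theorem}\label{thm:exact}
Let $r$ be a sufficiently large odd integer and let $\ell$ be sufficiently large in terms of $r$. If $\pi(\C^r_\ell)\ge\delta_r$, then $\gcd(r,\ell)=1$ and $\pi(\C^r_\ell)=\delta_r$.
\end{theorem}

\subsection{Preparation}

We shall use the Loomis--Whitney inequality \cite{LW}: if a subset of a product of $r$ finite sets has density $y$, and each of its $r$ projections along one coordinate has density at most $u$, then $y^{r-1}\le u^r$.

Let $X\subseteq U^s$ be closed under reordering, and define neighbourhoods and degrees in $X$ as before. The \emph{exchange graph} of $e\in X$ has vertex set $[s]$, with $p$ and $q$ adjacent if $N(e-p)\cap N(e-q)\ne\emptyset$. In this case the entries in positions $p,q$ can be swapped by a walk of three steps. Indeed, if these entries are $x,y$ and $v$ is a common neighbour, use $(x,y),(v,y),(v,x),(y,x)$.

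\begin{lemma}\label{lem:crude}
The members of $X$ with a disconnected exchange graph have measure at most $2(1-\m X)$ in $U^s$.
\end{lemma}

\begin{proof}
For $e\in X$ and $v\in U$, let $\kappa(e,v)$ be the number of entries of $(e,v)$ whose deletion leaves a member of $X$. Put
\[
c_1(e)=\frac1s\sum_{p}\frac{1-d(e-p)}{d(e-p)},\qquad c_2(e)=\E_v\frac{s+1-\kappa(e,v)}{\kappa(e,v)},
\]
and let both functions vanish outside $X$. Averaging over $U^{s-1}$ gives $\E c_1\le1-\m X$. Averaging over $U^{s+1}$ gives $\E c_2\le\E\frac{s+1-\kappa}{s+1}=1-\m X$. It therefore suffices to prove that $c_1(e)+c_2(e)\ge1$ when the exchange graph of $e$ is disconnected.

Split the positions into non-empty parts of sizes $\theta s$ and $(1-\theta)s$ with no edge between them. Let $W$ be the union of the sets $N(e-p)$ over the first part. The sets $N(e-p)$ for the second part avoid $W$, so $\omega=\m W\in(0,1)$. We have $\kappa(e,v)\le\theta s+1\le2\theta s$ for $v\in W$, and similarly for $v\notin W$ with $1-\theta$ in place of $\theta$. Thus
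\[
c_1(e)\ge\frac\theta\omega+\frac{1-\theta}{1-\omega}-1,\qquad 2c_2(e)\ge\frac\omega\theta+\frac{1-\omega}{1-\theta}-1 .
\]
Adding these gives $c_1(e)+2c_2(e)\ge2$, which suffices.
\end{proof}

\subsection{The structure of an extremal hypergraph}

For the rest of the section we assume the hypotheses of Theorem~\ref{thm:exact}, and write $\pi=\pi(\C^r_\ell)$. Let
\[
1/n\ll1/\ell\ll\rho\ll1/r .
\]
The notation $o(\cdot)$ refers to $r\to\infty$ and is uniform in all other parameters. We call a quantity \emph{tiny} if it is at most $3^{-r+o(r)}$.

Let $G$ have the largest number of edges among $n$-vertex $r$-graphs with no pseudocycle of length $\ell$. Replacing one vertex by a clone of another creates no such pseudocycle, so the measures of any two links differ by at most $k/n$. By Theorem~\ref{thm:blowup}, and as $1/2-\delta_r$ is tiny, every link has measure at least $1/2$ minus a tiny quantity.

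Lemma~\ref{lem:walks} and Theorem~\ref{thm:blowup} give $\lambda_\ell\le\pi$, as well as a subgraph $H\in\F_\ell$ of $G$ with $\m H\ge\pi-\rho^2$. In particular $\pi\le\lambda_\ell+\rho^2\le2/3$, and $1-2\lambda_\ell$ is tiny. We apply Theorem~\ref{thm:stability} to $H$. Since $r$ is odd, we may choose the parity by complementing $B$. We obtain a partition $V=A\cup B$ such that
\begin{equation}\label{eq:close}
\m{G\triangle P}\text{ is tiny, where }P=\{z\in V^r:z\text{ has an even number of entries in }B\}.
\end{equation}
Let $a=\m A$ and $b=\m B$. We have $A^r\subseteq P$, while $G[A]$ has density at most $\pi\le2/3$. So $a^r$ is tiny, and $a\le1/3+o(1)$. Also $\m P=(1-(1-2a)^r)/2$, so $(1-2a)^r$ is tiny. Hence every partition satisfying \eqref{eq:close} has
\[
a=\tfrac13+o(1),\qquad b=\tfrac23+o(1).
\]

The \emph{pattern} of a tuple is the set of positions in which it has an entry from $B$. The $r$-tuples with pattern $J$ form a \emph{box} of \emph{level} $|J|$. The boxes of level $i$ have total measure $\beta_i=\binom ria^{r-i}b^i$. Put $\theta_i=1-i/r$. We will use the standard estimate
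\begin{equation}\label{eq:entropy}
\frac1{r+1}\le\binom ri\theta_i^{r-i}(1-\theta_i)^i\le1 .
\end{equation}
For even $i\ge2$, let $m_i$ be the proportion of non-edges in a box of level $i$. By \eqref{eq:close}, $\sum_i\beta_im_i$ is tiny.

Call an edge of $G$ \emph{good} if its pattern $J$ is non-empty and of even size, and its exchange graph induces connected graphs on both $J$ and $[r]\setminus J$. Apply Lemma~\ref{lem:crude} with the entries in $J$ fixed, and then with the other entries fixed. This shows that
\begin{equation}\label{eq:five}
\text{in a box of even level $i\ge2$, the proportion of tuples that are not good edges is at most $5m_i$.}
\end{equation}

\begin{claim}\label{cl:pattern}
The pattern of a good edge is not invariant under the $\ell$-shift. Two good edges at distance at most $2r$ have the same pattern.
\end{claim}

\begin{proof}
Let $e$ be good, with pattern $J$. Let $\Gamma$ be generated by the transpositions that move $e$ to an edge at distance at most $4r+3$ from $e$. Every element of $\Gamma$ moves $e$ by a distance of at most $r!\,(4r+3)\le\ell/r$. So the $\ell$-shift is not in $\Gamma$, by Lemma~\ref{lem:walks}(b). On the other hand, $\Gamma$ contains all permutations that preserve $J$. This proves the first statement.

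If a good edge with pattern $J'$ is within distance $2r$ of $e$, then $\Gamma$ also contains all permutations that preserve $J'$. As $r$ is odd, $J'$ is not the complement of $J$. So if $J'\ne J$, the two patterns define different bipartitions of $[r]$. The transpositions in $\Gamma$ then form a connected graph, so $\Gamma$ is the full symmetric group, a contradiction.
\end{proof}

We can already show that $\gcd(r,\ell)=1$. If not, then $\gcd(r,\ell)\ge3$. The positions not divisible by $\gcd(r,\ell)$ form a pattern which is invariant under the $\ell$-shift and has even size $i\ge2r/3$. Now $\beta_i\ge(ab^2)^{r/3}\ge2^{-r}$, so $m_i<1/5$. By \eqref{eq:five} some good edge has this pattern, contrary to Claim~\ref{cl:pattern}.

\begin{claim}\label{cl:link}
The partition can be chosen so that, in addition to \eqref{eq:close}, the links of each vertex in $G$ and in $P$ differ by a set of tiny measure.
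\end{claim}

\begin{proof}
Start with any partition satisfying \eqref{eq:close}. Every face extends to at least $an$ members of $P$. So, by \eqref{eq:five}, the faces that extend to no good edge have tiny measure. Fix a vertex $x$, and let $\phi$ be the indicator function of the faces that are in the link of $x$ in $G$ and extend to a good edge. Then $1-2\E\phi$ is at most a tiny quantity. Suppose that $S'$ is obtained from $S$ by replacing one entry by a vertex of the other part. Then $\phi(S)+\phi(S')\le1$, since otherwise two good edges with different patterns would be at distance at most $3$.

Choose a uniformly random matching of $A$ into $B$ and a uniformly random face $S$. Obtain $S'$ by replacing the first matched entry of $S$ by its partner. If no entry is matched, put $S'=S$; this has the tiny probability $(b-a)^k$. The face $S'$ is also uniform, so $\E[1-\phi(S)-\phi(S')]=1-2\E\phi$. It follows that $\phi(S)=\phi(S')$ with tiny probability.

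Let $\chi(S)=\phi(S)+\sum_p\one_B(S_p)$ modulo $2$. Conditioning on $S_1\in A$, we find that $\chi(u,T)\ne\chi(v,T)$ with tiny probability, for independent uniform $u\in A$, $v\in B$ and $T\in V^{r-2}$. The same then holds for independent uniform $u,v\in V$, by passing through a random vertex of the other part when $u,v$ are in the same part. As $\chi$ is symmetric, resampling its entries one at a time shows that it is constant outside a set of tiny measure.

So, up to a set of tiny measure, each link in $G$ consists either of the faces with an even number of entries in $B$, or of those with an odd number. Move the vertices of the first kind to $A$ and those of the second kind to $B$. By \eqref{eq:close}, the vertices that change part have tiny measure. Hence so do the faces that change parity, and the new partition is as required.
\end{proof}

From now on we use this partition, and all the definitions above refer to it.

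\subsection{Counting edges of the wrong parity}

Call an edge \emph{$j$-good} if it is joined to a good edge by a walk of at most $j$ steps inside its own box. For even $i\ge2$, let $u_i$ be the proportion of tuples in a box of level $i$ that are not $10$-good edges, and let $M_i=\beta_iu_i$. Put $M_0=M_{r+1}=0$.

\begin{claim}\label{cl:even}
For even $i\ge2$ we have $u_i\le5m_i$. If $\theta_i\le6/7$, then $u_i\le2.6\,m_i$.
\end{claim}

\begin{proof}
The first bound follows from \eqref{eq:five}. Suppose that $\theta=\theta_i\le6/7$, and fix a box of level $i$. Let $y_j$ be the proportion of its tuples that are edges but are not $j$-good. Then $\beta_iy_j\le4\beta_im_i$ is tiny, so \eqref{eq:entropy} gives
\[
y_j^{1/r}\le\theta^\theta\Big(\frac{1-\theta}2\Big)^{1-\theta}+o(1)\le0.61 .
\]
For the last step, note that the function of $\theta$ here is log-convex, and equals $1/2$ at $0$ and $0.601\ldots$ at $6/7$.

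If an edge is not $(j+1)$-good, then no tuple of the box differing from it in at most one position is a $j$-good edge. Hence each projection of the set of such edges has density at most $m_i+y_j$. By the Loomis--Whitney inequality,
\[
y_{j+1}\le y_{j+1}^{1/r}(m_i+y_j)\le0.61(m_i+y_j).
\]
Therefore $u_i=m_i+y_{10}\le(1/0.39+5\cdot0.61^{10})\,m_i\le2.6\,m_i$.
\end{proof}

For odd $i$, let $x_i$ be the total measure of the edges of $G$ at level $i$.

\begin{claim}\label{cl:odd}
For odd $i$ we have $x_i\le\big(\theta_i(1-\theta_i)+o(1)\big)\big(M_{i-1}+\tfrac12M_{i+1}\big)$.
\end{claim}

\begin{proof}
Fix a pattern $J$ of size $i$, and write its box as $W_1\times\dots\times W_r$. Let $X$ be the set of edges in this box. It has density $x_i/\beta_i$ in the box, and we may assume that it is non-empty. For $z$ in the box, call the position $p$ \emph{live} if $z^{p\to v}$ is a $10$-good edge for some $v$, and \emph{dead} otherwise. This depends only on $z-p$, and the $10$-good edge must have pattern $J\triangle\{p\}$. By Claim~\ref{cl:pattern},
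\begin{equation}\label{eq:onelive}
\text{if $z,z'\in X$ are at distance at most $r$, $p$ is live for $z$ and $p'$ is live for $z'$, then $p=p'$.}
\end{equation}
Let $D_p$ be the proportion of the box for which $p$ is dead. Then $D_p\le u_{i+1}$ for $p\notin J$. If $i\ge3$, then also $D_p\le u_{i-1}$ for $p\in J$.

By \eqref{eq:onelive}, of any two positions at least one is dead for each $z\in X$. Hence $x_1\le2\beta_1u_2=o(1)M_2$ and $x_r\le2\beta_ru_{r-1}=o(1)M_{r-1}$. So assume that $3\le i\le r-2$, and write $\theta=\theta_i$.

For $z\in X$, let $d_p(z)$ be the proportion of $v\in W_p$ with $z^{p\to v}\in X$. Choose $z^0\in X$ uniformly, and define $z^1,\dots,z^r$ as follows. If $p$ is live for $z^{p-1}$, let $z^p=z^{p-1}$. If $p$ is dead, let $z^p$ be uniform among the members of $X$ that agree with $z^{p-1}$ outside $p$. Each $z^p$ is uniformly distributed in $X$, and by \eqref{eq:onelive} at most one step is live. Given $z^0$, the sequence is determined by $z^r$, and its probability is the product of $1/(d_p(z^p)|W_p|)$ over the dead steps. Splitting according to the live step, if any, we get
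\[
\E\Big[\prod_{p\text{ dead}}d_p(z^p)\ \Big|\ z^0\Big]\le\frac{|X|}{\prod_q|W_q|}+\sum_{p=1}^r\frac{|\{z\in X:z_p=z^0_p\}|}{\prod_{q\ne p}|W_q|}\le\frac{3^{-r+o(r)}}{\beta_i}.
\]
The last step uses \eqref{eq:close} for the first term and Claim~\ref{cl:link} for the others. Indeed, $X$ is disjoint from $P$, and the faces with as many entries in $B$ as $z^0-p$ have measure at least $\beta_i/r$. By Jensen's inequality, for uniform $z\in X$,
\begin{equation}\label{eq:logdeg}
\sum_p\E\big[\one_{p\text{ dead}}\log d_p(z)\big]\le-r\log3-\log\beta_i+o(r).
\end{equation}

Put $c_p=\theta/a$ for $p\notin J$ and $c_p=(1-\theta)/b$ for $p\in J$. Then $1/r\le c_p\le4$, and $\sum_p\log c_p=-\log\beta_i+o(r)$ by \eqref{eq:entropy}. Each $z\in X$ has at most one live position, so \eqref{eq:logdeg} yields
\[
\sum_p\E\Big[\one_{p\text{ dead}}\log\frac{c_p}{d_p(z)}\Big]\ge r\log3-o(r).
\]
The expected number of dead positions is between $r-1$ and $r$. A second application of Jensen's inequality thus gives $\sum_pc_p\,\E[\one_{p\text{ dead}}/d_p(z)]\ge(3-o(1))r$. Counting the tuples $z-p$ shows that $(x_i/\beta_i)\,\E[\one_{p\text{ dead}}/d_p(z)]\le D_p$. Hence
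\begin{align*}
(3-o(1))\,x_i\le\frac{\beta_i}r\sum_pc_pD_p
&\le\frac{\theta^2}a\,\beta_iu_{i+1}+\frac{(1-\theta)^2}b\,\beta_iu_{i-1}\\
&=\frac{\theta(1-\theta+1/r)}b\,M_{i+1}+\frac{(1-\theta)(\theta+1/r)}a\,M_{i-1}.
\end{align*}
Since $a=1/3+o(1)$ and $b=2/3+o(1)$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We have seen that $\gcd(r,\ell)=1$. Summing Claim~\ref{cl:odd} over odd $i$ and applying Claim~\ref{cl:even}, we get
\[
\sum_{i\text{ odd}}x_i\le\sum_{i\ge2\text{ even}}\Big(\frac32\theta_i(1-\theta_i)+o(1)\Big)\beta_iu_i\le\sum_{i\ge2\text{ even}}\beta_im_i .
\]
Here we used $\frac38\cdot2.6<1$ for $\theta_i\le6/7$, and $\frac32\cdot\frac6{49}\cdot5<1$ for $\theta_i>6/7$. So the edges of $G$ outside $A^r$ have measure at most $\sum_{i\ge2\text{ even}}\beta_i=f(a)$. By Theorem~\ref{thm:blowup}, $G[A]$ has density at most $\pi$. Proposition~\ref{prop:opt} now gives
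\[
\m G\le f(a)+a^r\pi\le\delta_r+a^r(\pi-\delta_r)\le\delta_r+\tfrac12(\pi-\delta_r).
\]
Letting $n\to\infty$ with $r$ and $\ell$ fixed, we conclude that $\pi\le\delta_r$.
\end{proof}

\section{Open problems}

We expect the assumption that $r$ is large to be unnecessary.

\begin{conjecture}
For every odd $r\ge5$ and every sufficiently large $\ell$ coprime to $r$, we have $\pi(\C^r_\ell)=\delta_r$.
\end{conjecture}

Our proof affords the loss $\exp(r^{3/4})$ in Theorem~\ref{thm:stability} only because $1-2\delta_r$ is exponentially small. Settling $r=5$ in this way would need a much more economical stability argument. The proof also says nothing about short cycles, and in particular does not address the conjecture that $\pi(\C^3_5)=2\sqrt3-3$.

For odd composite $r$ and $1<\gcd(r,\ell)<r$, Theorem~\ref{thm:main} gives only an upper bound, and it would be interesting to find the right construction. A cleaner case may be $r\equiv2\pmod4$ with $r\ge6$ and $\gcd(r,\ell)=2$. Here one can split the vertices into two equal parts, take all $r$-sets meeting each part in a positive even number of vertices, and iterate inside both parts. This gives $\pi(\C^r_\ell)\ge(2^{r-2}-1)/(2^{r-1}-1)$. Does equality hold for large $\ell$? Theorem~\ref{thm:stability} applies when $r$ is large, but the expansion factor in Section~\ref{sec:exact} drops from $3$ to $2$, which is not enough for our counting.

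\end{document}
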